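# Hankel determinants of linear combinations of moments and the Padé conjecture for meromorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a function that is meromorphic in the whole complex plane and holomorphic at the origin, and whose $n$-th diagonal Padé approximant has a pole tending to the origin as $n\to\infty$. No subsequence of these approximants converges uniformly in any neighbourhood of the origin. This disproves the Baker–Gammel–Wills conjecture for functions meromorphic in the plane, and also the local form of the conjecture. The proof uses decaying solutions of the Toda lattice to build slowly varying periodic Jacobi matrices with large entries and small spectrum. A Christoffel transformation of order three then forces a spurious pole at every index.

*2020 Mathematics Subject Classification.* Primary 41A21; Secondary 15A15, 30B70, 37K10, 42C05.

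*Key words and phrases.* Hankel determinants, formal orthogonal polynomials, Padé approximants, spurious poles, Toda lattice, Christoffel transformation.

## 1. Introduction

This article is about the zeroes of Hankel determinants of linear combinations of moments when no positivity is available.

Let $\mu_0,\mu_1,\dots$ be complex numbers for which all $H_n=\det_{0\le i,j\le n-1}(\mu_{i+j})$ are non-zero. The monic orthogonal polynomials with these moments satisfy
$$p_{n+1}(x)=(x-s_n)p_n(x)-t_{n-1}p_{n-1}(x),\qquad p_{-1}=0,\quad p_0=1,\tag{1.1}$$
with $t_n\ne0$. Krattenthaler [8] gives four proofs of a formula that expresses Hankel determinants of linear combinations of the moments in terms of the $p_n$. For a combination of two moments, it reads
$$\det_{0\le i,j\le n-1}(x\mu_{i+j}+\mu_{i+j+1})=(-1)^nH_n\,p_n(-x).\tag{1.2}$$

If the moments come from a positive measure, the zeroes of $p_n$ lie in the convex hull of its support. In general, locating them is the main problem of Padé approximation. Indeed, put $f(z)=\sum_{n\ge0}\mu_nz^{n+1}$. The *diagonal Padé approximant* $[n/n]_f$ is the rational function of degree at most $n$ with $f-[n/n]_f=O(z^{2n+1})$, and its denominator is $z^np_n(1/z)$.

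Baker, Gammel and Wills [1] conjectured that, for $f$ meromorphic in a disc about $0$, some subsequence of $([n/n]_f)$ converges locally uniformly in that disc, away from the poles of $f$. Counterexamples are known for discs of finite radius. They leave two questions open. Does the conjecture hold when the disc is the whole plane? And does some subsequence always converge uniformly in at least *some* neighbourhood of $0$? The answer to both is no.

**Theorem 1.** *There is a function $f(z)=\sum_{n\ge0}\mu_nz^{n+1}$, meromorphic in $\mathbb C$ and holomorphic in the unit disc, such that all $H_n$ are non-zero and $[n/n]_f$ has, for every sufficiently large $n$, a pole $z_n$ with*
$$\lim_{n\to\infty}z_n=0.$$
*In particular, no subsequence of the diagonal Padé approximants of $f$ converges uniformly in any neighbourhood of the origin.*

Equivalently, the determinants (1.2) have zeroes that tend to infinity along the full sequence of indices $n$. The proof also gives algebraic examples.

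**Corollary 2.** *For every $\varepsilon>0$ there is a function, holomorphic in the unit disc and quadratic over $\mathbb C(z)$, all but finitely many of whose diagonal Padé approximants have a pole in $|z|<\varepsilon$.*

*Remark.* The construction controls neither the growth of $f$ nor its distant poles. It does not decide the conjecture for *entire* functions.

Section 2 describes earlier work and the origin of our tools. Sections 3 and 4 show how to insert one periodic Jacobi matrix into a much slower oscillation without changing the spectrum. In Section 5 we iterate this. The result is a matrix with spectrum $[-2i,2i]$ which, near every index, resembles a constant matrix whose spectrum reaches far from the origin. In Section 6 we convert this property into spurious poles. In Section 7 we concatenate such matrices to obtain $f$.

## 2. History of the problem — and of the tools

**2.1. The conjecture.** Even for an entire function, the full diagonal sequence may diverge everywhere except at $0$; see Wallin [16]. On the other hand, Nuttall [12] and Pommerenke [13] proved that it converges in measure and in capacity, respectively, whenever $f$ is meromorphic in $\mathbb C$. Lubinsky [9] obtained locally uniformly convergent subsequences for entire functions whose coefficients decrease fast enough, and for a set of entire functions of the second category.

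The conjecture of [1] was disproved by Lubinsky [10], with a Rogers–Ramanujan continued fraction. Buslaev [3] then gave an algebraic counterexample that is holomorphic in the unit disc. Neither function is meromorphic in the plane. Moreover, both are continued fractions with bounded coefficients, so their full sequences of approximants converge uniformly near $0$. Weaker forms of the conjecture are discussed in [11, 14]. To my knowledge, the two forms refuted by Theorem 1 had remained open.

**2.2. The tools.** The idea of using a periodic continued fraction with a spurious pole in each residue class is Buslaev's [3]. For complex Jacobi matrices, and for normal families in this context, see Beckermann [2]. Non-trivial complex periodic operators with the spectrum of the free operator go back to Gasymov [6].

Solving the Toda lattice by matrix factorisation is classical (cf. Symes [15]), and Lemma 4 is an instance of the usual freezing of coefficients. The contraction argument in Lemma 5 is the Lyapunov–Perron method in a Wiener algebra, as used for vortex sheets by Duchon and Robert [4]. In Section 5 we enlarge a norm by tangential oscillations, imitating the construction of proper holomorphic discs (cf. Forstnerič and Globevnik [5]). Section 6 combines a polynomial mapping (cf. Geronimo and Van Assche [7]) with Christoffel's construction, which is explained in [8, Secs. 2.2 and 4].

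## 3. First step — a flow on periodic Jacobi matrices

In this section we define the Toda flow by factorisation. This allows us to jump over its singularities, and it shows that the flow acts locally.

A *Jacobi matrix* will always be a periodic matrix $J$, indexed by $\mathbb Z$, with
$$J_{n,n+1}=1,\qquad J_{n,n}=s_n,\qquad J_{n+1,n}=t_n\neq0,$$
and with all other entries zero. Thus $J\psi=x\psi$ is the recurrence (1.1).

For $a\neq0$, let $(a,b)\cdot J$ have the entries $b+as_n$ and $a^2t_n$. This corresponds to the substitution $x\mapsto ax+b$. Let $C(a,b)$ be the constant matrix with $s_n=b$ and $t_n=-a^2$. We measure closeness near the index $n$ by
$$d_n(J,J')=\sum_{j\in\mathbb Z}2^{-|j|}\big(|s_{n+j}-s'_{n+j}|+|t_{n+j-1}-t'_{n+j-1}|\big).$$

The *multipliers* of $J$ at $x$ are the two eigenvalues of the shift by one period, acting on the solutions of $J\psi=x\psi$. The *spectrum* of $J$ is the set of $x$ at which they have equal modulus. The spectrum of $C(a,b)$ is the segment with endpoints $b\pm2ia$.

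Outside the spectrum, let $\psi$ be the *dominant* solution, that is, the one belonging to the larger multiplier. Put $w_n(x)=\psi_{n-1}/\psi_n$, and define $w_n^*(x)$ likewise for the smaller multiplier. These functions are meromorphic, and both sequences satisfy
$$w_{n+1}=\frac1{x-s_n-t_{n-1}w_n}.\tag{3.1}$$
The composition of the maps (3.1) over one period has the attracting fixed point $w_0$ and the repelling fixed point $w_0^*$.

Suppose that $|s_n|,|t_n|\le\Gamma$ for all $n$, with $\Gamma\ge1$, and that $|x|\ge4\Gamma$. Then each map (3.1) sends the closed unit disc into $|w|\le\frac12$, with Lipschitz constant at most $\frac14$. Hence $x$ is not in the spectrum, and
$$|w_n|\le\tfrac12,\qquad |w_n^*|>1,\qquad |1/w_{n+1}-x|\le2\Gamma.\tag{3.2}$$
Furthermore, for such $x$, the value $w_n(x)$ is continuous under entrywise convergence of matrices obeying the bound $\Gamma$. We have $w_n(\infty)=0$ and $w_n^*(\infty)=\infty$.

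Let $\mathfrak A$ be the Banach algebra obtained as the closure of the bounded band matrices in the norm $\sup_i\sum_j|A_{ij}|$. A *factorisation* of $A\in\mathfrak A$ is an identity $A=LR$ in which $L$ is lower triangular with unit diagonal, $R$ is upper triangular, and both are invertible in the corresponding triangular subalgebra of $\mathfrak A$.

A factorisation is unique. Triangular truncation is bounded on $\mathfrak A$, so the inverse function theorem shows that every element near $1$ has a factorisation with factors near $1$. Consequently, the factorisable elements form an open set, on which $L$ and $R$ are continuous.

For $\tau\in\mathbb C$ we write
$$J\xrightarrow{\ \tau\ }J'\qquad\text{if $e^{\tau J}$ has a factorisation $LR$ and } J'=L^{-1}JL=RJR^{-1}.$$

**Lemma 3.** *Suppose that $J\xrightarrow{\tau}J'$.*

(a) *$J'$ is a Jacobi matrix with the same period and the same multipliers as $J$.*

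(b) *We have $J'\xrightarrow{-\tau}J$. If $J'\xrightarrow{\tau'}J''$, then $J\xrightarrow{\tau+\tau'}J''$.*

(c) *We have $(a,b)\cdot J\xrightarrow{\tau/a}(a,b)\cdot J'$.*

*Moreover, if $J(\cdot)$ solves the Toda equations*
$$\dot s_n=t_n-t_{n-1},\qquad \dot t_n=t_n(s_{n+1}-s_n)\tag{3.3}$$
*along the segment from $0$ to $\tau$, then $J(0)\xrightarrow{\tau}J(\tau)$.*

*Proof.* The two expressions for $J'$ show that it is tridiagonal, with superdiagonal $1$ and non-zero subdiagonal. Periodicity follows from uniqueness of the factorisation.

The entries of $e^{\pm\tau J}$ decay faster than exponentially away from the diagonal. By triangularity and the identities
$$L=e^{\tau J}R^{-1},\quad R=L^{-1}e^{\tau J},\quad L^{-1}=Re^{-\tau J},\quad R^{-1}=e^{-\tau J}L,$$
so do the entries of $L^{\pm1}$ and $R^{\pm1}$. Therefore $L^{\pm1}$ may be applied to solutions of the recurrence, and this proves (a). The factors may also be conjugated by $D=\operatorname{diag}(a^n)$. Since $(a,b)\cdot J=D(aJ+b)D^{-1}$, this proves (c).

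Assertion (b) follows from $e^{-\tau J'}=L^{-1}R^{-1}$ and $e^{(\tau+\tau')J}=Le^{\tau'J'}R$.

Finally, (3.3) says that $\dot J=[J,J_-]$, where $J_-$ is the strictly lower part of $J$. Solve $\dot L=LJ_-$ and $\dot R=(J-J_-)R$ with $L(0)=R(0)=1$. Differentiation shows that $LJL^{-1}=J(0)$ and then that $LR=e^{\tau J(0)}$. ∎

**Lemma 4.** *Fix $\tau$ and a compact set $\mathcal K$ of Jacobi matrices with a common period. Suppose that every $K\in\mathcal K$ admits a $K'$ with $K\xrightarrow{\tau}K'$. Then for every $\zeta>0$ there is an $\eta>0$ with the following property.*

*If $J$ is a Jacobi matrix of any period, and $K_n\in\mathcal K$ satisfy $d_n(J,K_n)\le\eta$ for all $n$, then there is a $J'$ with $J\xrightarrow{\tau}J'$, and $d_n(J',K_n')\le\zeta$ for all $n$.*

*Proof.* Here $o(1)$ refers to $\eta\to0$ and is uniform in all other data. The matrices $K_n$ and $K_{n+1}$ are both close to $J$ on a full period, so $\sup_n\|K_{n+1}-K_n\|=o(1)$.

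For a continuous map $A\colon\mathcal K\to\mathfrak A$, let $A^\sharp$ be the matrix whose $n$-th row is the $n$-th row of $A(K_n)$. Then $\|A^\sharp\|\le\max\|A(K)\|$. Approximating $A$ uniformly by band matrices, we see that
$$A^\sharp B^\sharp=(AB)^\sharp+o(1).\tag{3.4}$$

Write $e^{\tau K}=L(K)R(K)$. Since $J=K^\sharp+o(1)$, Equation (3.4) gives $e^{\tau J}=L^\sharp R^\sharp+o(1)$. It also shows that $L^\sharp$ and $R^\sharp$ have triangular inverses, equal to $(L^{-1})^\sharp+o(1)$ and $(R^{-1})^\sharp+o(1)$. Hence
$$(L^\sharp)^{-1}e^{\tau J}(R^\sharp)^{-1}=1+o(1),$$
and this has a factorisation with factors $1+o(1)$. So $e^{\tau J}$ has a factorisation with lower factor $L^\sharp+o(1)$, and $J'=(K')^\sharp+o(1)$. As $\sup_n\|K'_{n+1}-K'_n\|=o(1)$, the assertion follows. ∎

## 4. Second step — decaying solutions of the Toda lattice

We now construct solutions of (3.3) that converge to $C(1,0)$. It is essential that their admissible size does not depend on the period.

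With $t_n=-e^{u_n}$, the equations become
$$\dot u_n=s_{n+1}-s_n,\qquad \dot s_n=e^{u_{n-1}}-e^{u_n}.\tag{4.1}$$
Let $m\ge2$. For an $m$-periodic sequence $U_n=\sum_{k=0}^{m-1}\hat U_ke^{in\xi_k}$, where $\xi_k=2\pi k/m$, put $\|U\|=\sum_k|\hat U_k|$. This norm is submultiplicative and dominates the supremum norm. We use the analogous norm for trigonometric polynomials.

Let $\mathcal H$ be the linear operator with $\mathcal He^{ik\theta}=i\operatorname{sgn}(k)e^{ik\theta}$, and let $\Omega$ be the closed sector $|\arg\tau|\le\pi/4$.

**Lemma 5.** *There are absolute constants $C_0$ and $0<\varepsilon_0\le\frac1{10}$, with $C_0\varepsilon_0\le\frac12$, such that the following holds.*

(a) *Let $U$ be $m$-periodic with mean zero and $\|U\|<\varepsilon_0$. Then (4.1) has an $m$-periodic solution on $\Omega$ for which $u(0)=U$ and both $s$ and $u$ have mean zero. It is holomorphic in $\tau$ and $U$, and it vanishes for $U=0$. With $\nu=\sin(\pi/m)$, the solutions for two initial values satisfy*
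$$\|s(\tau)-\tilde s(\tau)\|+\|u(\tau)-\tilde u(\tau)\|\le C_0\|U-\tilde U\|\,e^{-\nu\operatorname{Re}\tau}.\tag{4.2}$$

(b) *Consider two $m$-periodic solutions on $[0,\infty)$ with $u$ bounded and $|\operatorname{Im}u_n|<\pi/2$. If they have the same $u(0)$, then they agree up to an additive constant in $s$.*

(c) *Let $U_1$ and $U_2$ be trigonometric polynomials with frequencies $\pm1$ and $\pm2$, respectively. For small $\delta\ge0$, put*
$$U=\delta U_1+\delta^2U_2,\qquad V=\mathcal H\big(U+\tfrac14\delta^2U_1^2\big),\tag{4.3}$$
*and let $\theta_n=2\pi n/m$. Then the solution in* (a) *with $u_n(0)=U(\theta_n)$ satisfies*
$$|s_n(0)-V(\theta_n)|\le C\delta^3+o(1)\qquad(m\to\infty).$$
*Here $C$ and the term $o(1)$ depend only on a bound for $\|U_1\|+\|U_2\|$.*

*Proof.* (a) Put $g=e^u-1-u$. For $0<k<m$ let $\omega=\omega_k=2\sin(\xi_k/2)$, so that $\omega\ge2\nu$. Eliminating $s$ gives $\hat u_k''=\omega^2(\hat u_k+\hat g_k)$. We solve this equation by setting $\hat u_0=0$ and
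$$\hat u_k(\tau)=\hat U_ke^{-\omega\tau}-\frac\omega2\left(\int_0^\tau e^{-\omega(\tau-y)}\hat g_k(y)\,dy+\int_0^\infty e^{-\omega y}\big(\hat g_k(\tau+y)-e^{-\omega\tau}\hat g_k(y)\big)dy\right).\tag{4.4}$$

We work with functions that are continuous on $\Omega$ and holomorphic inside, with the submultiplicative norm
$$\sum_k\sup_{\tau\in\Omega}e^{\nu\operatorname{Re}\tau}|\hat u_k(\tau)|.$$
Suppose that $|\hat g_k|\le Ge^{-\nu\operatorname{Re}\tau}$. Then the integral part of (4.4) is at most $3Ge^{-\nu\operatorname{Re}\tau}$ in modulus, and its derivative is at most $3\omega Ge^{-\nu\operatorname{Re}\tau}$. Since $g$ vanishes to second order in $u$, Equation (4.4) is a contraction on a ball whose radius is independent of $m$. The fixed point is holomorphic and uniformly Lipschitz in $U$.

Now put $\hat s_0=0$ and $\hat s_k=\hat u_k'/(e^{i\xi_k}-1)$. This gives a solution of (4.1). Since $|e^{i\xi_k}-1|=\omega_k$, we also get (4.2). The bounds on $\varepsilon_0$ are achieved by decreasing it.

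(b) The mean of $u$ is conserved, so $v=u-\tilde u$ has mean zero. We have $\ddot v=\mathcal D(e^u-e^{\tilde u})$, where the operator $(\mathcal Dv)_n=2v_n-v_{n-1}-v_{n+1}$ is positive definite on sequences of mean zero. For $E=\langle\mathcal D^{-1}v,v\rangle$ we obtain
$$\ddot E=2\langle\mathcal D^{-1}\dot v,\dot v\rangle+2\operatorname{Re}\langle e^u-e^{\tilde u},v\rangle\ge0,$$
because $\operatorname{Re}e^z>0$ in the strip $|\operatorname{Im}z|<\pi/2$. A bounded, non-negative, convex function on $[0,\infty)$ that vanishes at $0$ is identically zero. Hence $u=\tilde u$, and (4.1) gives the assertion about $s$.

(c) Differentiating (4.4) at $\tau=0$, we find
$$\hat s_k(0)=ie^{-i\xi_k/2}\Big(\hat U_k+\omega_k\int_0^\infty e^{-\omega_ky}\hat g_k(y)\,dy\Big).$$
In the norm used in (a), we have
$$u=\delta U_1e^{-\omega_1\tau}+O(\delta^2),\qquad\text{and hence}\qquad g=\tfrac12\delta^2U_1^2e^{-2\omega_1\tau}+O(\delta^3).$$
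As $m\to\infty$, the quotient $\omega_2/(\omega_2+2\omega_1)$ tends to $\frac12$. The factor $ie^{-i\xi_k/2}$ tends to $i$ for $k=1,2$, and to $-i$ for $k=m-1,m-2$. This gives the claim. ∎

We write $S(U)$ for the Jacobi matrix at time $0$ of the solution in (a). By (b), it does not depend on the choice of period, and it is compatible with shifts of the index. Also by (b), the matrix at time $\tau$ is $S(u(\tau))$ as soon as $\|u(\tau)\|<\varepsilon_0$.

Let $K(\alpha)$ be a family of Jacobi matrices, with $\alpha$ in a manifold $X$. We call the family *stable* if there are a period $m$, a number $T\ge0$, and a smooth compactly supported map $\kappa$ from $X$ to the $m$-periodic sequences of mean zero, such that
$$\|\kappa(\alpha)\|\le\varepsilon_0/2\qquad\text{and}\qquad K(\alpha)\xrightarrow{\ T\ }S(\kappa(\alpha)).$$
A stable family is continuous. By Lemma 3 and (4.2), *each of its members has the same multipliers as $C(1,0)$, and therefore has spectrum $[-2i,2i]$.*

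The next lemma inserts an arbitrary stable family into a slow wave. We run the flow forward until the family is small, superpose it on the wave, and run the flow back.

**Lemma 6.** *Let $K(\alpha,\theta)$ be a stable family on $X\times\mathbb R/2\pi\mathbb Z$. Let $U(\alpha,\theta)$ and $V(\alpha,\theta)$ be trigonometric polynomials in $\theta$ of degree at most $2$ and mean zero, which are smooth and compactly supported in $\alpha$, with $\|U\|\le\varepsilon_0/4$. Let $\varepsilon>0$, and suppose that, for all large $M$ and all $\alpha$, the diagonal entries of $S\big((U(\alpha,2\pi n/M))_n\big)$ satisfy*
$$|s_n-V(\alpha,2\pi n/M)|\le\varepsilon/2.$$

*Then for every $\zeta>0$ there is a stable family $J(\alpha)$ on $X$ with the following properties.*

(a) *For all $\alpha$ and $n$ there are $\theta$ and $\epsilon\in\mathbb C$ with $|\epsilon|\le\varepsilon$ such that*
$$d_n\Big(J(\alpha),\ \big(e^{U(\alpha,\theta)/2},\,V(\alpha,\theta)+\epsilon\big)\cdot K(\alpha,\theta)\Big)\le\zeta.$$

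(b) *If, for some $\alpha$, we have $U(\alpha,\cdot)=0$ and $K(\alpha,\theta)$ is independent of $\theta$, then $J(\alpha)=K(\alpha,\theta)$.*

*Proof.* We suppress $\alpha$; all estimates are uniform in it. Put $a(\theta)=e^{U(\theta)/2}$, so that $|\arg a(\theta)|<\pi/8$. Let $m$, $T_0$ and $\kappa_0$ be the data of the stable family $K$.

*Flowing forward.* For large $T$, consider the solution in Lemma 5(a) with initial value $\kappa_0(\theta)$, and let $\kappa(\theta)$ be its $u$-component at time $a(\theta)T-T_0\in\Omega$. By Lemma 3, for every $c\in\mathbb C$,
$$(a(\theta),c)\cdot K(\theta)\xrightarrow{\ T\ }(a(\theta),c)\cdot S(\kappa(\theta)).\tag{4.5}$$

By (4.2) and Cauchy's estimates, $\kappa$ and each of its $\theta$-derivatives tend to zero as $T\to\infty$. Expand $\kappa_n(\theta)$ in a double Fourier series in $n$ and $\theta$. We fix $T$ so large that the sum of the moduli of its coefficients is at most $\min\{\varepsilon_0/4,\ \varepsilon/(4C_0)\}$.

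*Superposition.* Let $M$ be a large multiple of $m$, and let $\theta_n=2\pi n/M$. Let $W$ be the $M$-periodic sequence $U(\theta_n)+\kappa_n(\theta_n)$ with its mean subtracted. That mean is $O(1/M)$. We have
$$\|W\|\le\varepsilon_0/2,\qquad \|W_{\cdot+m}-W\|=O(1/M).\tag{4.6}$$

Let $c_n$ be the average of the diagonal entries of $S(W)$ with indices $n,\dots,n+m-1$. By (4.2) and the hypothesis, for large $M$ we have
$$|c_n|\le1,\qquad |c_n-V(\theta_n)|\le\varepsilon.$$
We claim that
$$\sup_n d_n\big(S(W),\ (a(\theta_n),c_n)\cdot S(\kappa(\theta_n))\big)\longrightarrow0\qquad(M\to\infty).\tag{4.7}$$

Suppose that this fails along a sequence of triples $(M,\alpha,n)$. Passing to a subsequence, we may assume that $n\bmod m$ is constant, that $U(\theta_n)\to U_*$, and that $\kappa(\theta_n)\to\kappa_*$. Take the solutions of (4.1) that start at $S(W)$, and shift them by multiples of $m$ so that $n$ is moved into $[0,m)$.

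These solutions and their time derivatives are uniformly bounded. Hence a subsequence converges, entrywise and locally uniformly in time, to a solution on $[0,\infty)$ with
$$|u_j|\le\tfrac12\qquad\text{and}\qquad u(0)=U_*+\kappa_*.$$
By (4.2) and (4.6), this limit is $m$-periodic.

Let $(s^*,u^*)$ be the solution in Lemma 5(a) with initial value $\kappa_*$, and put $a_*=e^{U_*/2}$. Then
$$\big(a_*s^*(a_*\tau),\ U_*+u^*(a_*\tau)\big)$$
is another $m$-periodic solution with the same $u(0)$. By Lemma 5(b), the two agree up to a constant in $s$. Since $s^*$ has mean zero, that constant is $\lim c_n$. This contradiction proves (4.7).

*Flowing back.* The matrices $(a(\theta),c)\cdot S(\kappa(\theta))$ with $|c|\le1$ form a compact set that does not depend on $M$. By (4.5), Lemma 4 applies to this set with $\tau=-T$. In view of (4.7), for large $M$ we obtain a matrix $J$ with $S(W)\xrightarrow{-T}J$ that satisfies (a).

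Since $W$ is smooth and compactly supported in $\alpha$, the family $J$ is stable. In the situation of (b) we have $W=\kappa$, so that $J=K$. ∎

## 5. Third step — slowly varying matrices with small spectrum

A wave $(U,V)$ as in Lemma 6 replaces the constant matrix $C(a,b)$, locally, by $C(ae^{U/2},b+aV)$. We now choose waves that push the pair $(a,b)$ outwards for *every* value of $\theta$.

For $\lambda\ge1$, define a norm on $\mathbb C^2$ by
$$N_\lambda(a,b)^2=\lambda|a|^2+(1+\lambda^{-1})|b|^2.$$

**Lemma 7.** *For $\lambda\ge1$ and $\beta\in\mathbb C$ there are trigonometric polynomials $U_1$ and $U_2$, with frequencies $\pm1$ and $\pm2$, which are smooth in $(\lambda,\beta)$, vanish for $|\beta|\ge3\lambda$, and have the following property. For every $\Lambda$ and all sufficiently small $\delta>0$, the functions (4.3) satisfy*
$$N_\lambda\big(e^{U(\theta)/2},\,\beta+V(\theta)\big)\ge N_{\lambda+\delta^2/2}(1,\beta)\tag{5.1}$$
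*for all $\lambda\le\Lambda$, all $\beta$ and all $\theta$.*

*Proof.* Put $h=1+\lambda^{-1}$ and $\gamma_\pm=\lambda\pm2ih\bar\beta$, and let $D=|\gamma_+|^2+|\gamma_-|^2$, which is positive. Define
$$\mathcal L(Y)=\operatorname{Re}(\lambda Y+2h\bar\beta\,\mathcal HY).$$
For $k\ge1$ we have
$$\mathcal L(Ae^{ik\theta}+Be^{-ik\theta})=\operatorname{Re}\big((\gamma_+A+\overline{\gamma_-B})\,e^{ik\theta}\big).\tag{5.2}$$

Let $\chi$ be a smooth real function that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Set
$$U_1=\chi(|\beta|/\lambda)\,D^{-1/2}\big(\bar\gamma_-e^{i\theta}-\bar\gamma_+e^{-i\theta}\big).$$
Then $\mathcal L(U_1)=0$. Taylor expansion therefore gives
$$N_\lambda(e^{U/2},\beta+V)^2=N_\lambda(1,\beta)^2+\delta^2\big(\mathcal L(U_2)+G\big)+O(\delta^3),$$
where
$$G=\tfrac\lambda2(\operatorname{Re}U_1)^2+h|\mathcal HU_1|^2+\tfrac h2\operatorname{Re}\big(\bar\beta\,\mathcal H(U_1^2)\big).$$

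We can write $G=G_0-\operatorname{Re}(we^{2i\theta})$, where the mean $G_0$ is at least $\chi(|\beta|/\lambda)^2$. By (5.2), the choice
$$U_2=D^{-1}\big(\bar\gamma_+we^{2i\theta}+\bar\gamma_-\bar we^{-2i\theta}\big)$$
yields $\mathcal L(U_2)+G=G_0$. The term $O(\delta^3)$ is uniform for $\lambda\le\Lambda$, because $U=V=0$ when $|\beta|\ge3\lambda$.

On the other hand, with $\lambda'=\lambda+\delta^2/2\le2\lambda$,
$$N_{\lambda'}(1,\beta)^2-N_\lambda(1,\beta)^2=\frac{\delta^2}2\Big(1-\frac{|\beta|^2}{\lambda\lambda'}\Big).$$
If $|\beta|\le2\lambda$, this is at most $\delta^2/2$, while $G_0\ge1$. If $|\beta|\ge2\lambda$, it is at most $-\delta^2/2$, while $G_0\ge0$. In both cases (5.1) follows for small $\delta$. ∎

For the concatenation in Section 7 we need a continuous path of matrices. In the following statement it matters that the sets $\Sigma_j$ are fixed before the accuracies $\eta_j$ are prescribed.

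**Proposition 8.** *There are compact sets $\Sigma_j\subset(\mathbb C\setminus\{0\})\times\mathbb C$, for $j\ge4$, such that*
$$\rho_j:=\tfrac12\min_{(a,b)\in\Sigma_j}\ \max_\pm|b\pm2ia|\longrightarrow\infty,\tag{5.3}$$
*and such that the following holds for any positive numbers $\eta_j$.*

*There is a continuous path $K(\sigma)$, $\sigma\ge4$, of Jacobi matrices with spectrum $[-2i,2i]$, having a common period on each bounded interval. For every $\sigma\in[j,j+1]$ and every $n\in\mathbb Z$, there is an $(a,b)\in\Sigma_j$ with*
$$d_n\big(K(\sigma),C(a,b)\big)\le\eta_j.$$

*Proof.* *Choice of the waves.* Divide each interval $[k,k+1]$, $k\ge1$, into $M_k$ equal parts. Let $1=\lambda_0<\lambda_1<\cdots$ be the division points, and define $\delta_\ell>0$ by $\lambda_{\ell+1}=\lambda_\ell+\delta_\ell^2/2$.

By a *wave of level $\ell$* we mean a pair (4.3) that comes from Lemma 7 with $\lambda=\lambda_\ell$, any $\beta$, and $0\le\delta\le\delta_\ell$. For $\lambda_\ell\in[k,k+1)$, let $C_k>0$ be a constant for which Lemma 5(c) holds for all these waves; it can be chosen independently of $M_k$. Put $\varepsilon^{(\ell)}=4C_k\delta_\ell^3$. The sum of the $\varepsilon^{(\ell)}$ belonging to $[k,k+1)$ is $O(C_kM_k^{-1/2})$.

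We may therefore take the $M_k$ so large that (5.1) holds for $\delta=\delta_\ell$, that
$$\sum_\ell\varepsilon^{(\ell)}\le\tfrac1{16},\tag{5.4}$$
and that all waves satisfy
$$\|U\|\le\varepsilon_0/4,\qquad |e^{U/2}-1|\le\tfrac1{10},\qquad |V|\le\tfrac1{10}.\tag{5.5}$$

Let $\chi_\ell\colon\mathbb R\to[0,1]$ be smooth, supported in $[\lambda_\ell,4\lambda_{\ell+1}^2]$, and equal to $1$ on $[\lambda_{\ell+1},4\lambda_\ell^2]$. At the parameter $(\sigma,\beta)$ we use the wave of level $\ell$ with $\delta=\chi_\ell(\sigma)\delta_\ell$.

For $\sigma\ge4$, define integers $1\le p\le q$ by
$$4\lambda_{p-1}^2\le\sigma<4\lambda_p^2,\qquad \lambda_q\le\sigma<\lambda_{q+1}.$$
The levels $p,\dots,q-1$ have full amplitude, and the levels outside $[p-1,q]$ have amplitude zero. Furthermore, $\lambda_q/\lambda_p\to\infty$ as $\sigma\to\infty$.

*The sets $\Sigma_j$.* Start from $(a_{q+1},b_{q+1})=(1,0)$. For $\ell=q,q-1,\dots,p-1$, put
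$$(a_\ell,b_\ell)=\big(a_{\ell+1}e^{U/2},\ b_{\ell+1}+a_{\ell+1}V\big),\tag{5.6}$$
where $(U,V)$ is the wave of level $\ell$ at $(\sigma,b_{\ell+1}/a_{\ell+1})$, evaluated at an arbitrary angle. Let $\Sigma_j$ be the closure of the set of all pairs
$$(a,b)=\Big(a_{p-1},\ b_{p-1}+\sum_{\ell=p-1}^{q}a_{\ell+1}\epsilon_\ell\Big),\qquad|\epsilon_\ell|\le\varepsilon^{(\ell)},\tag{5.7}$$
that arise for $\sigma\in[j,j+1]$. By (5.5), this is a compact subset of $(\mathbb C\setminus\{0\})\times\mathbb C$.

Again by (5.5), a single step (5.6) changes any norm $N_\lambda$ by a factor between $\frac12$ and $2$. At full amplitude, (5.1) and homogeneity give
$$N_{\lambda_\ell}(a_\ell,b_\ell)\ge N_{\lambda_{\ell+1}}(a_{\ell+1},b_{\ell+1}).$$
Put $N=N_{\lambda_p}(a_{p-1},b_{p-1})$. It follows that
$$N\ge\tfrac14\sqrt{\lambda_q}\qquad\text{and}\qquad |a_\ell|\le4N\quad(p\le\ell\le q+1).$$

By (5.4), the sum in (5.7) has modulus at most $N/4$. Hence
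$$N_{\lambda_p}(a,b)\ge N-\sqrt2\,N/4\ge N/2\ge\sqrt{\lambda_q}/8,$$
and so
$$\max_\pm|b\pm2ia|^2\ge|a|^2+|b|^2\ge\frac{N_{\lambda_p}(a,b)^2}{2\lambda_p}\ge\frac{\lambda_q}{128\lambda_p}.$$
This proves (5.3).

*The matrices.* We define stable families $K_\ell(\sigma,\beta)$ on $\mathbb R\times\mathbb C$, beginning with $K_0=C(1,0)$. Given $K_\ell$, let $(U,V)$ be the wave of level $\ell$ at $(\sigma,\beta)$. It vanishes outside a compact set of parameters. Therefore
$$(\sigma,\beta,\theta)\longmapsto K_\ell\big(\sigma,\ (\beta+V(\theta))\,e^{-U(\theta)/2}\big)$$
is a stable family. By Lemma 5(c) we may apply Lemma 6 to it, with $\varepsilon=\varepsilon^{(\ell)}$ and with an accuracy $\zeta_\ell$ that is specified below. We call the result $K_{\ell+1}$.

By Lemma 6(b), we have $K_{\ell+1}(\sigma,\cdot)=K_\ell(\sigma,\cdot)$ whenever $\chi_\ell(\sigma)=0$. In particular, $K_{p-1}(\sigma,\cdot)=C(1,0)$. Moreover, on each bounded $\sigma$-interval, $K_\ell(\sigma,0)$ is independent of $\ell$ once $\ell$ is large. We call this matrix $K(\sigma)$. It has the required continuity, periods and spectrum.

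Now fix $n$ and apply Lemma 6(a) successively at the levels $q,q-1,\dots,p-1$. The actions compose according to the rule
$$(a,b)\cdot\big((a',b')\cdot J\big)=(aa',b+ab')\cdot J,$$
and the action of $(a,b)$ multiplies $d_n$ by at most $\max\{|a|,|a|^2\}$. We obtain a pair (5.7) with
$$d_n\big(K(\sigma),C(a,b)\big)\le\sum_{\ell=p-1}^q2^q\zeta_\ell.$$

A given level $\ell$ occurs in this sum only for $\sigma$ in a bounded set. So we can choose $\zeta_\ell$ in advance in such a way that $2^q\zeta_\ell\le2^{-\ell-1}\eta_j$ whenever it occurs for some $\sigma\in[j,j+1]$. ∎

## 6. Fourth step — Christoffel's construction and Montel's theorem

For a constant matrix, the function $w_n$ has branch points at $b\pm2ia$. By Montel's theorem, single-valued approximations to it cannot omit three values in a region containing one of these points. The absence of spurious poles only says that *one* value is omitted. We close this gap by substituting $x^3$ for $x$ and applying a Christoffel transformation with three nodes. One omitted function of $x$ then becomes three omitted functions of $x^3$.

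Let $J$ be a Jacobi matrix with $|s_n|,|t_n|\le\Gamma$, where $\Gamma\ge1$. Put $v_n=1/w_{n+1}$, so that $v_n=\psi_{n+1}/\psi_n$ for the dominant solution.

**Lemma 9.** *There is an absolute constant $C_1\ge4$ such that the following holds for real $c$ with $c^3\ge C_1\Gamma$.*

(a) *For $k=3n+j$ with $j\in\{0,1,2\}$, there are unique polynomials $P_k$ of degree $2-j$ and $Q_k$, monic of degree $j$, such that*
$$Q_k(x)\,v_n(x^3)=P_k(x)\qquad\text{for }x=c,2c,3c.\tag{6.1}$$
*The quotient $P_k/Q_k$ is not constant.*

(b) *There is a Jacobi matrix $\widetilde J$, with three times the period of $J$ and continuous in $J$ and $c$, whose spectrum is the preimage of the spectrum of $J$ under $x\mapsto x^3$.*

(c) *Suppose that $x$ lies neither in this spectrum nor in $\{c,2c,3c\}$, that $Q_k(x)\ne0$, and that $v_n(x^3)=P_k(x)/Q_k(x)$. Then $x$ is a pole of the function $\widetilde w_k$ belonging to $\widetilde J$.*

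*Proof.* (a) The conditions (6.1) are three homogeneous linear equations for the four coefficients of $P_k$ and $Q_k$. By (3.2), $v_n(x^3)=x^3+O(\Gamma)$ at the nodes. After scaling its columns, the matrix of the system is therefore within $O(1/C_1)$ of the matrix of values at $1,2,3$ of the monomials
$$1,\dots,x^{2-j},\qquad x^3,\dots,x^{3+j}.$$
All $3\times3$ minors of the latter matrix are non-zero, by Descartes' rule of signs. For large $C_1$ the same is true of our matrix. So the solution is unique up to a factor, and all four coefficients are non-zero.

Suppose that $P_k/Q_k$ were constant. Then $j=1$, and $v_n(x^3)$ would take the same value at two of the nodes. For large $C_1$ this is impossible.

(b) and (c). Consider the vector space with the basis of symbols $x^i\psi_n$, where $0\le i\le2$ and $n\in\mathbb Z$. Multiplication by $x$ is defined on it through the relation
$$x^3\psi_n=\psi_{n+1}+s_n\psi_n+t_{n-1}\psi_{n-1}.$$
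Substituting $x=c,2c,3c$, and for $\psi$ the dominant solution at $x^3$, gives three linear forms. Their common kernel $\mathcal N$ is invariant under multiplication by $x$.

For $k=3n+j$, let $E_k$ be the span of
$$\psi_n,\dots,x^{2-j}\psi_n,\qquad \psi_{n+1},\dots,x^j\psi_{n+1}.$$
By (a), the three forms are independent on $E_k$, and $E_k\cap\mathcal N$ is spanned by
$$\varphi_k=Q_k(x)\psi_{n+1}-P_k(x)\psi_n.\tag{6.2}$$

In each of the three cases for $j$, the space $E_{k-1}+E_k+E_{k+1}$ has dimension $6$ and contains $xE_k$. Its intersection with $\mathcal N$ thus has dimension $3$.

Give $x^i\psi_n$ the weight $3n+i$. Then $\varphi_k$ has highest weight $k+3$, and $x\varphi_k$ has highest weight $k+4$, both with coefficient $1$. Hence $\varphi_{k-1},\varphi_k,\varphi_{k+1}$ form a basis of that intersection, and
$$x\varphi_k=\varphi_{k+1}+\tilde s_k\varphi_k+\tilde t_{k-1}\varphi_{k-1}.$$
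Since $\deg P_k=2-j$, the element $x\varphi_k$ does not lie in $E_k+E_{k+1}$. Therefore $\tilde t_{k-1}\ne0$. These coefficients define $\widetilde J$, and they are periodic and continuous as asserted.

For a numerical value of $x$, Formula (6.2) maps solutions for $J$ at $x^3$ to solutions for $\widetilde J$ at $x$, and it commutes with the shift by one period. Its determinant is $\pm(P_0Q_1-P_1Q_0)$. This is a polynomial of degree exactly $3$ that vanishes at the three nodes. Away from the nodes, the map is therefore an isomorphism that preserves the multipliers. By continuity, the multipliers agree at the nodes as well.

This proves (b). Under the assumptions of (c), the dominant solution for $\widetilde J$ vanishes at the index $k$, which proves (c). ∎

**Lemma 10.** *Fix $\Gamma\ge1$, $\rho\ge2$, a compact set of real numbers $c$ with $c^3\ge C_1\Gamma$, and a compact set $\Sigma\subset(\mathbb C\setminus\{0\})\times\mathbb C$ on which $\max_\pm|b\pm2ia|>\rho$. Then there is an $\eta>0$ with the following property.*

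*Let $J$ have spectrum $[-2i,2i]$ and entries bounded by $\Gamma$. If $d_n(J,C(a,b))\le\eta$ for some $(a,b)\in\Sigma$, then each of $\widetilde w_{3n}$, $\widetilde w_{3n+1}$, $\widetilde w_{3n+2}$ has a pole in $|x|>\rho^{1/3}$.*

*Proof.* Suppose not. After shifting indices and passing to a subsequence, we obtain a fixed $k\in\{0,1,2\}$, numbers $c^{(\nu)}\to c$, and matrices $J^{(\nu)}$ converging entrywise to some $C(a,b)$ with $(a,b)\in\Sigma$, such that $\widetilde w_k^{(\nu)}$ has no pole in $|x|>\rho^{1/3}$.

For $|y|\ge4\Gamma$, the functions $v^{(\nu)}=v_0^{(\nu)}$ converge to the corresponding function $v$ of $C(a,b)$. It satisfies
$$(2v-y+b)^2=(y-b-2ia)(y-b+2ia).\tag{6.3}$$
Consequently, the polynomials $P_k^{(\nu)}$ and $Q_k^{(\nu)}$ converge to the polynomials $P_k$ and $Q_k$ of $C(a,b)$.

Put $r=P_k/Q_k$. This is a non-constant rational function of degree at most $2$, so it is not invariant under $x\mapsto e^{2\pi i/3}x$. Hence there is a finite set $Z$ such that, for $y\notin Z$, the three cube roots of $y$ are neither nodes nor zeroes of $Q_k$, and $r$ takes three distinct values at them.

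Consider a small disc whose closure lies in $\{|y|>\rho\}\setminus Z$. Let $x_1(y),x_2(y),x_3(y)$ be the three branches of the cube root there. By Lemma 9(c), for large $\nu$ the meromorphic function $v^{(\nu)}(y)$ is nowhere equal to any of the functions
$$P_k^{(\nu)}(x_i(y))\big/Q_k^{(\nu)}(x_i(y)),\qquad i=1,2,3.$$
These three functions converge to holomorphic functions with pairwise distinct values. Montel's theorem, applied to the cross-ratio, shows that the $v^{(\nu)}$ form a normal family on the disc.

By Vitali's theorem, $v$ extends to a single-valued meromorphic function on the connected set $\{|y|>\rho\}\setminus Z$, and (6.3) continues to hold there. However, the right-hand side of (6.3) has a simple zero in $|y|>\rho$. It has no single-valued square root in a punctured neighbourhood of that zero. This is a contradiction. ∎

We combine the results obtained so far.

**Proposition 11.** *There are a continuous path $J(\sigma)$, $\sigma\ge0$, of Jacobi matrices, having a common period on each bounded interval, and a continuous positive function $\varrho(\sigma)$ tending to $0$, such that*

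(a) *the spectrum of $J(\sigma)$ lies in $|x|<\varrho(\sigma)$;*

(b) *for every $n$, the function $w_n(\sigma;x)$ belonging to $J(\sigma)$ has a pole in $|x|>1/\varrho(\sigma)$.*

*Proof.* Take $\Sigma_j$ and $\rho_j$ from Proposition 8, and discard finitely many $j$ so that $\rho_j\ge2$. Put
$$\Gamma_j=1+\max_{\Sigma_j}\big(|a|^2+|b|\big).$$
Choose a continuous function $c(\sigma)$ with $c(\sigma)^3\ge C_1\Gamma_j$ on $[j,j+1]$. Let $\eta_j\le1$ be given by Lemma 10 for these data, and let $K(\sigma)$ be the path provided by Proposition 8. Its entries are bounded by $\Gamma_j$ on $[j,j+1]$.

The matrix $\widetilde K(\sigma)$ has its spectrum in $|x|<2$. For $\sigma\in[j,j+1]$, each of its functions $\widetilde w_k$ has a pole in $|x|>\rho_j^{1/3}$.

Choose a continuous function $\varrho\to0$ with $\varrho^2\ge2\rho_j^{-1/3}$ on $[j,j+1]$. Then
$$J(\sigma)=\big(\varrho(\sigma)/2,\,0\big)\cdot\widetilde K(\sigma)$$
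has both properties. It remains to translate the parameter so that it starts at $0$. ∎

## 7. Proof of Theorem 1 — concatenation

We now move along the path of Proposition 11 in small steps, staying for a long time at each of them. The sequence of pairs $(s_k,t_{k-1})_{k\ge0}$ will consist of consecutive blocks. The $i$-th block consists of $N_i$ full periods of $J(\sigma_i)$, where $0=\sigma_0<\sigma_1<\cdots$.

The quotients $p_{k-1}/p_k$ of the polynomials (1.1) obey (3.1), with initial value $0$. Below, distances between values are chordal, and exteriors of discs include the point $x=\infty$. Near that point, all the uniformity that we need is supplied by the estimates leading to (3.2).

*Proof of Theorem 1.* *Choice of the points $\sigma_i$.* By (3.2), we can fix $R_0>\max\varrho$ such that $w_0^*(0;x)\ne0$ for $|x|\ge R_0$. For $j\ge0$, let
$$X_j=\Big\{x:\ |x|\ge\max_{[j,j+1]}\varrho\Big\}.$$
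There is a $\Delta_j>0$ such that the following holds for all $\sigma\in[j,j+1]$.

(i) On $X_j$, the distance between $w_0(\sigma;x)$ and $w_0^*(\sigma;x)$ exceeds $2\Delta_j$.

(ii) Suppose that $1/\varrho(\sigma)\ge R_0$. Let $w$ be meromorphic and within $2\Delta_j$ of $w_0(\sigma;\cdot)$ on $|x|\ge R_0$. Then, for every $n\ge0$, the image of $w$ under the first $n$ maps (3.1) of $J(\sigma)$ has a pole in $|x|>1/\varrho(\sigma)$.

Assertion (i) follows by compactness. Suppose that (ii) failed for every $\Delta_j$. Choose a sequence of counterexamples along which $\sigma$ converges, the residue of $n$ modulo the period is constant, and the distance from $w$ to $w_0$ tends to zero. In a coordinate that sends $w_0$ and $w_0^*$ to $0$ and $\infty$, a full period acts as multiplication by a number of modulus less than $1$. Hence the images converge uniformly to the function $w_n$ of the limiting matrix. This contradicts Proposition 11(b), by Hurwitz's theorem.

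Subdivide each interval $[j,j+1]$ so finely that, for consecutive division points $\sigma_i$ and $\sigma_{i+1}$, the functions $w_0(\sigma_i;\cdot)$ and $w_0(\sigma_{i+1};\cdot)$ are within $\Delta_j$ of each other on $X_j$. In what follows, $j=j(i)$ is determined by $\sigma_i,\sigma_{i+1}\in[j,j+1]$.

We choose the numbers $N_i$ recursively, subject to two requirements.

*First requirement: the poles.* Assume that, at the beginning of block $i$, the quotient $p_{k-1}/p_k$ is nowhere equal to $w_0^*(\sigma_i;\cdot)$ on $|x|\ge R_0$. For $i=0$ this holds by the choice of $R_0$.

Under iteration of the period map, the quotient converges to $w_0(\sigma_i;\cdot)$ uniformly on $|x|\ge R_0$. We take $N_i$ so large that it is within $\Delta_j$ of this function at the end of the block. It is then within $2\Delta_j$ of $w_0(\sigma_{i+1};\cdot)$.

By (i), our assumption holds again for block $i+1$. By (ii), once $i$ is large, *every* $p_k$ whose index lies in block $i+1$ has a zero $x_k$ with
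$$|x_k|>1/\varrho(\sigma_{i+1}).\tag{7.1}$$
This is true whatever the length of block $i+1$ may be.

*Second requirement: meromorphic continuation.* Let $F_i(x)$ be the value of the continued fraction
$$\cfrac{t_{-1}}{x-s_0-\cfrac{t_0}{x-s_1-\cfrac{t_1}{x-s_2-\cdots}}}\tag{7.2}$$
when block $i$ is continued forever. Thus $F_i$ is obtained by inserting the tail $1/w_0^*(\sigma_i;x)$ into the finite continued fraction formed by the earlier blocks. It is meromorphic outside the spectrum of $J(\sigma_i)$, and it vanishes at infinity.

By (i) and the choice of the subdivision, we have $w_0^*(\sigma_{i+1};x)\ne w_0(\sigma_i;x)$ throughout $X_j$. Hence the backward iterates of $w_0^*(\sigma_{i+1};\cdot)$ under the period map of $J(\sigma_i)$ converge to $w_0^*(\sigma_i;\cdot)$, uniformly on $X_j$. It follows that $F_{i+1}\to F_i$ uniformly on $X_j$ as $N_i\to\infty$. We take $N_i$ so large that the distance between $F_{i+1}$ and $F_i$ is at most $2^{-i}$ on $X_j$.

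*Conclusion.* Since $\varrho\to0$, the functions $F_i$ converge locally uniformly on $\widehat{\mathbb C}\setminus\{0\}$, in the chordal metric. Their limit $F$ is meromorphic there, and $F(\infty)=0$. Therefore
$$f(z)=F(1/z)$$
is meromorphic in $\mathbb C$ and holomorphic at $0$.

The $n$-th convergent of (7.2) has denominator $p_n$, and it is in lowest terms because all $t_k$ are non-zero. For all large $i$ it agrees with $F_i$ up to $O(x^{-2n-1})$, and hence it agrees with $F$ to that order. So, as a function of $z=1/x$, it is $[n/n]_f$. Moreover, the standard evaluation of the Hankel determinants of (7.2) (cf. [8, Eq. (1.3)]) gives
$$H_n=t_{-1}^{\,n}\prod_{k=0}^{n-1}t_k^{\,n-k-1}\ne0.$$

By (7.1), the points $z_n=1/x_n$ are poles of $[n/n]_f$, and they tend to $0$. Finally, replacing $f(z)$ by $f(\gamma z)$ with a small $\gamma>0$ makes $f$ holomorphic in the closed unit disc, and it preserves all the other assertions. ∎

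*Proof of Corollary 2.* With $\gamma$ as above, the functions $f_i(z)=F_i(1/(\gamma z))$ converge uniformly on the closed unit disc to a function without poles there. Hence they are holomorphic in that disc for large $i$.

The continued fraction of $f_i$ is infinite and eventually periodic, so $f_i$ is quadratic over $\mathbb C(z)$. By (7.1), all but finitely many of its diagonal Padé approximants have a pole in $|z|<\varrho(\sigma_i)/\gamma$. It remains to take $i$ large. ∎
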